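\documentclass[11pt]{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ssm}{\smallsetminus}

\title[Expanding circle actions via Anosov flows]{A characterization of expanding circle actions via Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
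We show that three classes of minimal group actions on the circle coincide: the locally discrete expanding actions of class $C^{1+\alpha}$, the actions of hyperbolic groups with a Cannon--Thurston map, and the actions whose square, minus a closed equivalence relation with finite classes, is the orbit space of a regular cover of a $3$-dimensional Anosov flow. We use this flow to extend Deroin's rigidity theorem from analytic to $C^2$ actions, and we show that rigidity fails in class $C^{1+\alpha}$ for every $\alpha<1$. It also follows that the geodesic flow of every closed hyperbolic $3$-manifold is a finite-to-one factor of an Anosov flow on a closed $3$-manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A group $G$ of circle diffeomorphisms is \emph{expanding} if for every $x\in S^1$ some $g\in G$ has $g'(x)>1$. It is \emph{locally discrete} if no sequence of nontrivial elements converges to the identity, in the $C^1$ topology, on a nondegenerate interval. In this paper a group acting on the circle is always a subgroup of $\mathrm{Homeo}_+(S^1)$, and its action is always assumed to be minimal.

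The model example is a cocompact Fuchsian group. There, the complement of the diagonal in $S^1\times S^1$ is the orbit space of the geodesic flow of $\HH^2$, so the circle alone determines an Anosov flow in dimension three. This is an instance of the \emph{reconstruction problem}, which asks when a group action comes from a flow. The problem was treated by Barthelm\'e--Fenley--Mann \cite{BFM25} and Baik--Wu--Zhao \cite{BWZ24}, and solved by Mann--Taylor \cite{MT26} for transitive pseudo-Anosov flows on closed orientable manifolds. These works start from a plane with two foliations, or from a circle with two laminations. For a circle with no extra structure, the known characterizations lead back to the model example. Convergence groups are Fuchsian \cite{Tuk88,Gab92,CJ94}, and Deroin \cite{Der20} proved that a finitely generated, locally discrete, expanding group of \emph{analytic} diffeomorphisms is conjugate to a uniform lattice in a finite cover of $\mathrm{PSL}_2(\RR)$.

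Hyperbolic geometry supplies many other actions. If $G$ is a non-elementary hyperbolic group acting on $S^1$, a \emph{Cannon--Thurston map} is a continuous equivariant map $\pi\colon S^1\to\partial G$. Such maps exist for fibered hyperbolic $3$-manifolds \cite{CT07}, for hyperbolic $3$-manifolds with a quasigeodesic pseudo-Anosov flow \cite{Fen16}, and for hyperbolic extensions of surface groups \cite{Mit98}. Fenley--Mann--Potrie \cite{FMP26} recently used them to disprove Verjovsky's conjecture in dimension four, and raised the question of classifying these maps and finding their general properties.

We show that these actions are exactly the locally discrete expanding ones, and that each of them reconstructs a $3$-dimensional Anosov flow, whatever the dimension of $\partial G$.

\begin{theorem}\label{th:main}
For a group $G$ acting minimally on $S^1$, the following are equivalent.
\begin{enumerate}
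\item The action is topologically conjugate to a locally discrete, expanding action of class $C^{1+\alpha}$, for some $\alpha>0$.
\item $G$ is a non-elementary hyperbolic group and the action has a Cannon--Thurston map.
\item There is a closed, $G$-invariant equivalence relation $\sim$ on $S^1$ with finite classes such that
\[
\orb=\{(x,y)\in S^1\times S^1 : x\not\sim y\}
\]
is the orbit space of the lift of an Anosov flow on a closed $3$-manifold $Y$ to a regular cover with deck group $G$.
\end{enumerate}
\end{theorem}

In (3), the identification of $\orb$ with the orbit space is $G$-equivariant, and takes the \emph{vertical} foliation $\{x=\mathrm{const}\}$ and the \emph{horizontal} foliation $\{y=\mathrm{const}\}$ to the stable and unstable foliations. We allow $Y$ and its cover to be disconnected. The universal cover of a component of $\orb$ is a bifoliated plane of the kind characterized in \cite{MT26}. The group acting on that plane is a closed $3$-manifold group, and is an extension of a finite index subgroup of $G$ by a free group (Remark~\ref{rem:components}).

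The flow in (3) maps onto the geodesic flow of $G$. This gives a Peano curve phenomenon for flows, in which dimension three fills dimension five.

\begin{corollary}\label{cor:factor}
Let $N$ be any closed hyperbolic $3$-manifold. There is a transitive topological Anosov flow $\psi$ on a closed $3$-manifold $Y$, and a continuous finite-to-one surjection $Y\to T^1N$ that intertwines $\psi$ with the geodesic flow. Moreover, $\psi$ is orbit equivalent to a smooth Anosov flow.
\end{corollary}

The flow is also a tool for studying the circle action, and we use it to find the H\"older regularity at which Deroin's theorem begins to hold. Call an action a \emph{Fuchsian lift} if it has an equivariant finite covering map onto $\partial\HH^2$, where $G$ acts on $\partial \HH^2$ through a cocompact Fuchsian group.

\begin{theorem}\label{th:rigidity}
Every minimal, locally discrete, expanding group of $C^2$ circle diffeomorphisms is a Fuchsian lift. For every $\alpha<1$, there is a minimal, locally discrete, expanding group of $C^{1+\alpha}$ diffeomorphisms that is not.
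\end{theorem}

Two limitations should be stated. The covering map in Theorem~\ref{th:rigidity} is only shown to be continuous. And we do not determine which hyperbolic groups satisfy (2). In particular, we do not decide whether the fundamental group of a closed hyperbolic manifold of dimension at least four can.

\subsection{Outline and strategy of proof}
Section~\ref{sec:prelim} sets up expanding sequences on the circle and conformal structures on $\partial G$. Section~\ref{sec:CT} uses them to prove that (1) and (2) are equivalent.

Section~\ref{sec:flow} builds the flow. The geodesic flow of $G$ lives on pairs of points of $\partial G$, and Fenley--Mann--Potrie replace one point of the pair by a point of the circle. We replace both, much as Putnam \cite{Put05} resolves a Smale space in its stable and unstable directions separately. The same section recovers $\partial G$ from the flow, which completes Theorem~\ref{th:main}.

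In Section~\ref{sec:rigidity} we attach a continuous function to $\orb$ when the action is $C^2$. It has bounded variation on vertical leaves, and transitivity of the flow forces it to be monotone there. Since it factors through $\pi$, the map $\pi$ must be a covering. Section~\ref{sec:examples} gives the examples below $C^2$.

\section{Dynamics on the circle and on the boundary}\label{sec:prelim}

We identify $S^1$ with $\RR/\mathbb Z$, write $B(x,r)$ for the open arc of radius $r$ about $x$, and write $|I|$ for the length of an arc $I$.

\subsection{Expanding sequences}
Suppose $G$ is an expanding group of $C^{1+\alpha}$ diffeomorphisms. By compactness, there are a finite set $S_0\subset G$ and constants $\lambda>1$ and $r<1/4$ with the following property: for each $z\in S^1$, some $s\in S_0$ has $s'>\lambda$ on the closure of $B(z,r)$. We then say that $s$ \emph{expands at} $z$. Let $L$ be the maximum of $|\log s'|$ over $s\in S_0$. The next notion is due to Sullivan \cite{Sul85}.

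\begin{definition}
An \emph{expanding sequence at $x$} is a sequence $(g_n)_{n\ge0}$ with $g_0=1$ and $g_{n+1}=s_ng_n$, where $s_n\in S_0$ expands at $g_nx$.
\end{definition}

Expanding at $z$ is an open condition on $z$. So any finite initial part of an expanding sequence at $x$ also begins an expanding sequence at all nearby points.

\begin{lemma}[Distortion]\label{lem:distortion}
There is a constant $H$ such that, for every expanding sequence $(g_n)$ at any point $x$, the map $g_n^{-1}$ has derivative at most $\lambda^{-n}$ on $B(g_nx,r)$, and $\log (g_n^{-1})'$ is $\alpha$-H\"older there with constant $H$.
\end{lemma}

\begin{proof}
The map $s_k^{-1}$ sends $B(g_{k+1}x,r)$ into $B(g_kx,r)$ with derivative less than $\lambda^{-1}$. Hence $g_kg_n^{-1}$ is $\lambda^{k-n}$-Lipschitz on $B(g_nx,r)$ for $k\le n$. Now write
\[
\log(g_n^{-1})'=\sum_{k<n}\log(s_k^{-1})'\circ g_{k+1}g_n^{-1}
\]
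and sum a geometric series of H\"older constants.
\end{proof}

Local discreteness says that there is essentially one way to expand at a point.

\begin{lemma}[Merging]\label{lem:merge}
Suppose $G$ is also locally discrete. There are a finite set $F\subset G$ and, for each $\gamma\in G$, an integer $n(\gamma)$ with the following property. If $(g_n)$ and $(h_m)$ are expanding sequences at $x$ and $\gamma x$, if $n\ge n(\gamma)$, and if
\[
|\log (h_m\gamma)'(x)-\log g_n'(x)|\le L,
\]
then $h_m\gamma g_n^{-1}\in F$.
\end{lemma}

\begin{proof}
Let $f=h_m\gamma g_n^{-1}$ and $z=g_nx$, so that $|\log f'(z)|\le L$. On $B(z,r)$, the H\"older constant of $\log(\gamma g_n^{-1})'$ is at most $H+C_\gamma\lambda^{-\alpha n}$, where $C_\gamma$ is that of $\log\gamma'$. Choose $n(\gamma)$ so that this is at most $H+1$. On $B(fz,r)$, the H\"older constant of $\log(h_m^{-1})'$ is at most $H$. Comparing derivatives at the centers, we find that
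\[
\gamma g_n^{-1}B(z,r_*)\subset h_m^{-1}B(fz,r),\qquad\text{where } r_*=re^{-L-2H-1}.
\]
So on $B(z,r_*)$, the function $\log f'$ is bounded and $\alpha$-H\"older, with constants that depend only on $H$ and $L$.

Let $F$ be the set of elements of $G$ that satisfy these bounds on some arc of radius $r_*$. If $F$ were infinite, the Arzel\`a--Ascoli theorem would give distinct $f_j\in F$ converging in $C^1$, on a fixed arc, to a map with positive derivative. Then $f_{j+1}^{-1}f_j$ would converge to the identity in $C^1$ on a smaller arc, contradicting local discreteness.
\end{proof}

\subsection{Conformal structures on the boundary}
We write $\partial^2G$ for the space of pairs of distinct points of $\partial G$. The following collects standard facts.

\begin{proposition}\label{prop:conformal}
Let $G$ be a non-elementary hyperbolic group. There are a metric $\rho\le1$ on $\partial G$, positive Lipschitz functions $Dg\colon\partial G\to\RR$ satisfying the chain rule, a nonatomic probability measure $\mu$, and constants $Q,c>0$ such that:
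\begin{enumerate}
\item[(a)] $\rho(g\xi,g\eta)^2=Dg(\xi)\,Dg(\eta)\,\rho(\xi,\eta)^2$.
\item[(b)] $\mu(gE)=\int_E(Dg)^Q\,d\mu$ for every Borel set $E$.
\item[(c)] The action $g(\xi,\eta,t)=(g\xi,g\eta,t-\log Dg(\xi))$ on $\partial^2G\times\RR$ is properly discontinuous and cocompact.
\item[(d)] For $\xi\ne\eta$, some $g$ has $\rho(g\xi,g\eta)\ge c$ and $\sup Dg\le (c\,\rho(\xi,\eta))^{-1}$.
\end{enumerate}
If $G$ acts properly and cocompactly on a $\mathrm{CAT}(-1)$ space $Z$, one can take $Q$ to be the exponential growth rate of an orbit in $Z$. If $Z=\HH^n$ and the action is free, translation in $t$ on the quotient in \textup{(c)} is the geodesic flow of $Z/G$.
\end{proposition}

\begin{proof}
Let $Z$ be the given $\mathrm{CAT}(-1)$ space, or else $G$ with a suitably rescaled Green metric. In both cases $Z$ is roughly geodesic and strongly hyperbolic \cite{NS16}. Fix $o\in Z$, and use Gromov products based at $o$ to define
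\[
\rho(\xi,\eta)=e^{-(\xi|\eta)},\qquad Dg(\xi)=e^{2(g^{-1}o|\xi)-d(o,go)}.
\]
Let $\mu$ be the normalized Hausdorff measure of $\rho$, and $Q$ its dimension. For (a), (b) and the value of $Q$, see \cite{Bou95,BHM11,NS16}.

For (c), send $(\xi,\eta,t)$ to a point with Busemann coordinate $t$ on a rough geodesic from $\eta$ to $\xi$. This map is proper and equivariant up to bounded error. For $Z=\HH^n$ it is the Hopf parametrization. For (d), choose $g^{-1}o$ within bounded distance of a center of the triangle $(o,\xi,\eta)$. Then $o$ is near a rough geodesic from $g\xi$ to $g\eta$, while $Dg\le e^{d(o,go)}$ and $d(o,go)=(\xi|\eta)+O(1)$.
\end{proof}

\section{Expanding actions and Cannon--Thurston maps}\label{sec:CT}

\subsection{Construction of the map}
We first prove that (1) implies (2). Hyperbolicity of the group is also a step in Deroin's analytic theorem \cite{Der20}, and deducing it from merging rays is close in spirit to Nekrashevych's hyperbolic groupoids \cite{Nek15}. We use the following criterion.

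\begin{theorem}[{\cite[Proposition 3.1]{Bow14}}]\label{th:guess}
Suppose that each pair of vertices $g,h$ of a connected graph lies in a chosen connected subgraph $\LL(g,h)$. Suppose there is $R$ such that $\LL(g,h)$ always lies in the $R$-neighborhood of $\LL(g,k)\cup\LL(k,h)$, and has diameter at most $R$ when $d(g,h)\le 1$. Then the graph is hyperbolic.
\end{theorem}

\begin{proposition}\label{prop:CT}
A locally discrete, expanding group $G$ of $C^{1+\alpha}$ diffeomorphisms is non-elementary hyperbolic and has a Cannon--Thurston map $\pi$. For any expanding sequence $(g_n)$ at $x$, the sequence $(g_n^{-1})$ is a quasigeodesic with endpoint $\pi(x)$, and its constants do not depend on $x$ or on the sequence.
\end{proposition}

\begin{proof}
Along an expanding sequence, $\log g_n'(x)$ increases in steps of size between $\log\lambda$ and $L$. So in Lemma~\ref{lem:merge}, every large $n$ has a matching $m$. It follows that $S_0\cup F$ generates $G$. Let $|\cdot|$ be the associated word length, and put $d(g,h)=|gh^{-1}|$.

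Fix $x_0\in S^1$ and define the \emph{height} $b(g)=\log g'(x_0)$, a Lipschitz function on $G$. For each $g$, choose an expanding sequence $(g_n)$ at $gx_0$, and call $(g_ng)$ the \emph{ray} of $g$. For $t\ge b(g)$, let $g(t)$ be the first point of this ray with height at least $t$. Its height is at most $t+L$. Lemma~\ref{lem:merge} with $\gamma=hg^{-1}$ now gives, for each $R$, a number $T(R)$ such that
\begin{equation}\label{eq:merge}
d(g,h)\le R,\quad t\ge\max\{b(g),b(h)\}+T(R)\quad\Longrightarrow\quad d(g(t),h(t))\le1,
\end{equation}
whichever rays were chosen.

Let $m(g,h)$ be the least $t\ge\max\{b(g),b(h)\}$ such that $d(g(s),h(s))\le1$ for all $s>t$. Let $\LL(g,h)$ consist of the two rays, up to $g(m(g,h)+1)$ and $h(m(g,h)+1)$, and the edge joining these points if they differ. By \eqref{eq:merge}, it has bounded diameter when $d(g,h)\le1$.

Given a third element $k$, put $t=\max\{m(g,k),m(k,h)\}$. Then $g(t+1)$ and $h(t+1)$ are at distance at most $2$. Applying \eqref{eq:merge} to the tails of the rays bounds $m(g,h)-t$ above by a constant. So every point of $\LL(g,h)$ is within bounded distance of some $g(s)$ or $h(s)$ with $s\le t$. By symmetry, consider $g(s)$. If $s\le m(g,k)$, it lies in $\LL(g,k)$. Otherwise $s\le m(k,h)$, and $g(s)$ is within distance $1$ of $k(s)\in\LL(k,h)$. By Theorem~\ref{th:guess}, $G$ is hyperbolic.

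Inversion takes $d$ to the usual left-invariant word metric. For an expanding sequence at $x$, the function $g\mapsto\log g'(x)$ is uniformly Lipschitz for $d$ and grows at a definite rate along the sequence. So $(g_n^{-1})$ is a uniform quasigeodesic. By Lemma~\ref{lem:merge}, its endpoint $\pi(x)$ depends only on $x$, and $\pi(\gamma x)=\gamma\pi(x)$. Nearby points have expanding sequences with long common initial parts, so $\pi$ is continuous.

Finally, an elementary hyperbolic group is amenable, so it preserves a probability measure on $S^1$. By minimality it is then conjugate to a group of rotations. This is impossible, because $g_n$ maps the shrinking arcs $g_n^{-1}B(g_nx,r)$ onto arcs of length $2r$.
\end{proof}

\subsection{Proof of the reverse implication}
Now suppose that $G$ is non-elementary hyperbolic and $\pi\colon S^1\to\partial G$ is a Cannon--Thurston map. Fix the data of Proposition~\ref{prop:conformal}. Since $G$ acts minimally on $\partial G$, the map $\pi$ is onto. It is nonconstant on every arc, since otherwise minimality on $S^1$ would make it locally constant.

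For fundamental groups of closed negatively curved manifolds, the next lemma is due to Fenley--Mann--Potrie \cite{FMP26}.

\begin{lemma}\label{lem:finite}
There is $k$ such that every fiber of $\pi$ has at most $k$ points. Moreover, every $\xi\in\partial G$ has $Dg(\xi)>1$ for some $g$.
\end{lemma}

\begin{proof}
Fix $\eta\ne\xi$. By cocompactness in (c), there are $g_n$ with $Dg_n(\xi)\to\infty$ and $\rho(g_n\xi,g_n\eta)\ge c_0$, where $c_0>0$ is independent of $\xi$. By (a), $Dg_n(\zeta)\to0$ for all $\zeta\ne\xi$, and hence $\rho(g_n\eta,g_n\zeta)\to0$. So $\rho(g_n\xi,g_n\zeta)\ge c_0/2$ for large $n$.

Now cut $S^1$ at $j$ points of $\pi^{-1}(\xi)$. Each of the $j$ arcs contains a point outside this fiber. So for large $n$, each is carried by $g_n$ to an arc whose $\pi$-image has diameter at least $c_0/2$. By uniform continuity of $\pi$, these $j$ arcs have length bounded below by a constant depending only on $c_0$. This bounds $j$.
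\end{proof}

\begin{proposition}\label{prop:smooth}
The action is conjugate to a locally discrete, expanding action by $C^1$ diffeomorphisms whose derivatives are $(1/Q)$-H\"older.
\end{proposition}

\begin{proof}
For a Borel set $E\subset S^1$, define
\[
\nu(E)=\int_{\partial G}\#\big(E\cap\pi^{-1}(\xi)\big)\,d\mu(\xi).
\]
The integrand is Borel when $E$ is an arc, being a limit of sums of indicator functions of images of subarcs. By Lemma~\ref{lem:finite} it is bounded, so it is Borel for all $E$ by the monotone class theorem. Thus $\nu$ is a finite, nonzero, nonatomic measure. By (b),
\begin{equation}\label{eq:nu}
\nu(gE)=\int_E(Dg\circ\pi)^Q\,d\nu .
\end{equation}
The support of $\nu$ is invariant, hence is all of $S^1$. Normalize $\nu$ and use it as the length on $S^1$. Each $g$ is then $C^1$, with $g'=(Dg\circ\pi)^Q$, and the action is expanding by Lemma~\ref{lem:finite}.

Let $I$ be an arc whose endpoints have images $\xi\ne\eta$, and take $g$ as in (d). By uniform continuity of $\pi$, we have $\nu(gI)\ge c_1$ for a constant $c_1>0$. By \eqref{eq:nu}, we have $\nu(gI)\le(c\rho(\xi,\eta))^{-Q}\nu(I)$. Therefore $\pi$ is $(1/Q)$-H\"older, and so is every derivative $g'$.

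Suppose that nontrivial elements $g_n$ converge to the identity in $C^1$ on an arc $I$. Choose $x,y\in I$ with $\pi x\ne\pi y$. The points $g_n(\pi x,\pi y,0)$ stay in a compact set, so by (c) there are only finitely many $g_n$. Thus some $g\ne1$ fixes $I$ pointwise, and so fixes the infinite set $\pi(I)$ pointwise. Such an element of a hyperbolic group has finite order. But a finite order element of $\mathrm{Homeo}_+(S^1)$ with a fixed point is trivial, a contradiction.
\end{proof}

\begin{remark}
Pulling back a conformal measure to obtain a $C^1$ structure is an idea of Tholozan, used in \cite{FMP26} for hyperbolic manifolds under the hypothesis that almost every fiber of $\pi$ is a single point. Counting with multiplicity makes that hypothesis unnecessary here.
\end{remark}

\section{The flow of a Cannon--Thurston map}\label{sec:flow}

\subsection{Construction of a $3$-manifold}
We continue to assume (2). Put
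\[
\orb=\{(x,y):\pi x\ne\pi y\},\qquad \wh Y=\orb\times\RR,
\]
and let $G$ act on $\wh Y$ by
\[
g(x,y,t)=\big(gx,\,gy,\,t-\log Dg(\pi x)\big).
\]
This action commutes with translation in $t$. We refer to \cite[Chapter 1]{BM25} for topological Anosov flows.

\begin{proposition}\label{prop:flow}
The quotient $Y=\wh Y/G$ is a closed $3$-manifold, and translation in $t$ induces a topological Anosov flow $\psi$ on $Y$. Its stable and unstable foliations come from the vertical and horizontal foliations of $\orb$. It is transitive on each component of $Y$.
\end{proposition}

\begin{proof}
The map
\[
\Pi\colon\wh Y\to\partial^2G\times\RR,\qquad \Pi(x,y,t)=(\pi x,\pi y,t)
\]
is equivariant and proper. By (c), the action on $\wh Y$ is therefore properly discontinuous and cocompact. It is free, since nontrivial elements of finite order have no fixed point in $S^1$. So $Y$ is a closed $3$-manifold.

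Write $\rho$ for $\rho(\pi x,\pi y)$. By (a) and \eqref{eq:nu}, the two length elements
\[
\ell^u=e^{Qt}\,d\nu(x),\qquad \ell^s=e^{-Qt}\rho^{-2Q}\,d\nu(y)
\]
are $G$-invariant. The arcs on which $x$ and $t$ are constant are permuted by $G$, and flowing for time $s$ multiplies their $\ell^s$-length by $e^{-Qs}$. The coordinate $\tau=t+2\log\rho$ transforms by $\tau\mapsto\tau+\log Dg(\pi y)$. So the arcs on which $y$ and $\tau$ are constant are also permuted by $G$, and the flow multiplies their $\ell^u$-length by $e^{Qs}$.

Cover $Y$ by finitely many images of compact product boxes in $\wh Y$. On each box, $\ell^u$ and $\ell^s$ are comparable to $d\nu(x)$ and $d\nu(y)$. Hence nearby orbits with the same $x$ converge uniformly in forward time and, if distinct, separate in backward time. The reverse holds for nearby orbits with the same $y$. This says that $\psi$ is topologically Anosov.

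The measure $\rho^{-2Q}\,d\nu(x)\,d\nu(y)\,dt$ is invariant under $G$ and under the flow. It descends to a finite measure of full support on $Y$. So $\psi$ is nonwandering, and hence transitive on each component \cite[\S1.4]{BM25}.
\end{proof}

Shannon \cite{Sha21} proved that a transitive topological Anosov flow on a closed $3$-manifold is orbit equivalent to a smooth Anosov flow. Together with Lemma~\ref{lem:finite}, this shows that (2) implies (3), where $x\sim y$ means $\pi x=\pi y$.

\begin{remark}\label{rem:components}
The number of components of $\orb$ meeting $\{x\}\times S^1$ is at most $k$. It is invariant and lower semicontinuous in $x$, so it is constant by minimality. Hence the set of these components is locally constant in $x$, and $\orb$ has at most $k$ components. Consequently, for each component $Y_0$ of $Y$, the image of $\pi_1(Y_0)\to G$ has index at most $k$. The kernel is the fundamental group of a noncompact surface, so it is free.
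\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
By Agol \cite{Ago13}, $N$ has an orientable finite cover $N'$ that fibers over the circle. The group $G=\pi_1(N')$ acts minimally on the circle at infinity of the fiber, with a Cannon--Thurston map \cite{CT07}. Take $Z=\HH^3$ in Proposition~\ref{prop:conformal}. Then $\Pi$ descends to a finite-to-one surjection $Y\to T^1N'$ that intertwines the flows, and we compose it with the covering $T^1N'\to T^1N$. The images of the finitely many components of $Y$ are closed and invariant. One of them contains a dense orbit and so is all of $T^1N$. Restrict to that component.
\end{proof}

We record the form in which transitivity will be used later. For a component $Y_0$ of $Y$, its \emph{domain} is the open and closed $G$-invariant subset of $\orb$ consisting of the orbits that project to $Y_0$. Segments and rectangles are always nondegenerate.

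\begin{lemma}[Crossing]\label{lem:cross}
If a vertical segment $\sigma$ and a compact rectangle $I\times J$ lie in the same domain, then $g\sigma\supset\{x\}\times J$ for some $g\in G$ and $x\in I$.
\end{lemma}

\begin{proof}
The points of $Y_0$ whose $\alpha$-limit set is $Y_0$ form a dense union of unstable leaves. So some interior point $p$ of $\sigma$ represents such an orbit. There are then $t_n\to-\infty$ and $g_n\in G$ with $g_n(p,t_n)$ in the interior of $I\times J\times[0,1]$. At level $t_n$, the $\ell^s$-length of each component of $\sigma\ssm\{p\}$ tends to infinity. Vertical segments in the box have bounded $\ell^s$-length. Since $\ell^s$ is invariant, $g_n\sigma$ crosses the rectangle for large $n$.
\end{proof}

\subsection{Recovering the boundary}
The next proposition completes the proof of Theorem~\ref{th:main}. It uses Bowditch's theorem \cite[Theorem 8.1]{Bow98}: if $G$ acts as a convergence group on a perfect metrizable compactum $X$, and every point is a conical limit point, then $G$ is hyperbolic and $X$ is equivariantly homeomorphic to $\partial G$.

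\begin{proposition}
If \textup{(3)} holds, then $G$ is non-elementary hyperbolic, and the quotient map $S^1\to S^1/{\sim}$ is a Cannon--Thurston map.
\end{proposition}

\begin{proof}
The space $X=S^1/{\sim}$ is compact, metrizable, connected and infinite, hence perfect. Let $\wh\psi$ be the lifted flow.

We begin with a consequence of hyperbolicity. Suppose that the $g_n\in G$ are distinct, and that $p=(x,y)$ and the points $g_np$ lie in a compact subset of $\orb$. Choose points $\wh p$ and $\wh q_n$ on these orbits, all in a compact subset of the cover. Then $g_n\wh\psi^{t_n}(\wh p)=\wh q_n$ for some $t_n$, and $|t_n|\to\infty$ by proper discontinuity. Suppose that $t_n\to+\infty$. Uniform contraction of local stable and unstable manifolds gives $\epsilon>0$ with
\begin{equation}\label{eq:hyp}
|g_nB(y,\epsilon)|\to0\qquad\text{and}\qquad|g_n^{-1}B(g_nx,\epsilon)|\to0 .
\end{equation}
If $t_n\to-\infty$, the same holds with $x$ and $y$ exchanged.

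Now take any sequence of distinct elements $g_n$. By Helly's theorem, after passing to a subsequence, suitable lifts of $g_n$ and $g_n^{-1}$ converge pointwise to nondecreasing functions $f$ and $f^*$ on $\RR$. Call $x\in S^1$ \emph{regular} if $f$ is continuous at its lifts. All but countably many points are regular. If $x$ is regular and $x_n\to x$, then $g_nx_n\to f(x)$.

If $x\not\sim y$ are regular, then $f(x)\sim f(y)$. Otherwise $g_n(x,y)$ stays in a compact subset of $\orb$, and the second limit in \eqref{eq:hyp} contradicts regularity of $x$ or of $y$. Since classes are finite, any two regular points are both inequivalent to some third one. So $f$ maps all regular points into a single class $A$. Likewise, $f^*$ maps its continuity points into a single class $R$.

If $x$ is not regular, then $f^*$ is constant with value $x$ on the interval that $f$ jumps over, so $x\in R$. Hence the images of any compact subset of $S^1\ssm R$ accumulate only on $A$. Thus $G$ acts on $X$ as a convergence group.

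Finally, given $x$, choose $y\not\sim x$ and follow the orbit $(x,y)$ forward. Since $Y$ is compact, there are $g_n$ satisfying \eqref{eq:hyp} with $g_n(x,y)\to(b,a)\in\orb$. Pass to a subsequence as above. By \eqref{eq:hyp}, $x$ is not regular and $f=a$ near $y$. So $x\in R$ and $a\in A$. In $X$, the $g_n$ therefore send $[x]$ toward $[b]$ and all other points toward $[a]\ne[b]$. This says that $[x]$ is a conical limit point.
\end{proof}

\section{Rigidity in class $C^2$}\label{sec:rigidity}

\begin{convention}
In this section, $G$ is a locally discrete, expanding group of $C^2$ diffeomorphisms, and $\pi$ is the map given by Proposition~\ref{prop:CT}. Lengths and derivatives refer to the $C^2$ coordinate, not to $\nu$.
\end{convention}

\subsection{A function on the orbit space}
Expanding at one coordinate of a point of $\orb$ contracts at the other.

\begin{lemma}\label{lem:backward}
For each compact $K\subset\orb$, there are a compact $K'\subset\orb$ and constants $C$, $r_0>0$ and $\theta<1$ with the following property. If $(x,y)\in K$ and $(g_n)$ is an expanding sequence at $y$, then for all $n$:
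\begin{enumerate}
\item[(i)] $g_n(x,y)\in K'$;
\item[(ii)] every expanding sequence $(h_m)$ at $g_nx$ has a term with $|h_mg_n|\le C$;
\item[(iii)] $g_n'(x)\le C\theta^n$, and $C^{-1}\le g_n'/g_n'(x)\le C$ on $B(x,r_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the Cayley graph, with all bounds depending only on $K$. A geodesic $\sigma$ from $\pi x$ to $\pi y$ passes within bounded distance of $1$. The quasigeodesic $(g_n^{-1})$ runs from $1$ to $\pi y$, so it stays near $\sigma$. Thus $g_n\sigma$ passes near $1$, which gives (i).

Also, $1$ is near the part of $\sigma$ that runs from near $g_n^{-1}$ to $\pi x$. Translating, $g_n$ is near a geodesic ray from $1$ to $\pi(g_nx)$, and hence near some $h_m^{-1}$. This gives (ii).

Finally, $g_n=h_m^{-1}\kappa$, where $\kappa$ lies in a fixed finite set and $\kappa x=h_m(g_nx)$. We have $m\ge|g_n|-C$, which grows linearly in $n$. So (iii) follows from Lemma~\ref{lem:distortion}.
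\end{proof}

Let $N(g)=g''/g'$, so that $N(gh)=(N(g)\circ h)\,h'+N(h)$. For $(x,y)\in\orb$ and an expanding sequence $(g_n)$ at $y$, define
\[
u(x,y)=\lim_{n\to\infty}N(g_n)(x)=\sum_{n\ge0}N(s_n)(g_nx)\,g_n'(x).
\]
By (iii), the series converges uniformly on compact sets. This function describes the affine structures on unstable leaves that appear in the work of Ghys \cite{Ghy93}. We will use its variation in place of the Schwarzian derivative, which is not defined in class $C^2$.

\begin{lemma}\label{lem:u}
The function $u$ is well defined and continuous on $\orb$, and it depends on $y$ only through $\pi y$. For all $\gamma\in G$,
\begin{equation}\label{eq:u}
u(x,y)=\gamma'(x)\,u(\gamma x,\gamma y)+N(\gamma)(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $(h_m)$ be an expanding sequence at a point $y_1$ with $\pi y_1=\gamma\pi y$. The quasigeodesics $(g_n^{-1})$ and $(\gamma^{-1}h_m^{-1})$ have the same endpoint. So $h_{m(n)}\gamma=\kappa_ng_n$, with $m(n)\to\infty$ and $\kappa_n$ in a finite set. Therefore
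\[
N(h_{m(n)}\gamma)(x)-N(g_n)(x)=N(\kappa_n)(g_nx)\,g_n'(x)\to0 .
\]
With $\gamma=1$, this shows that $u$ depends only on $x$ and $\pi y$. With $y_1=\gamma y$, it gives \eqref{eq:u}. Continuity follows from uniform convergence, since nearby points share long initial parts of expanding sequences.
\end{proof}

In particular, $\gamma$ rescales increments of $u$ along vertical segments by a positive factor:
\begin{equation}\label{eq:increments}
u(x,y_1)-u(x,y_2)=\gamma'(x)\big(u(\gamma x,\gamma y_1)-u(\gamma x,\gamma y_2)\big).
\end{equation}

\begin{lemma}[Bounded variation]\label{lem:BV}
For each compact $K\subset\orb$, the total variation of $u$ along vertical segments in $K$ is uniformly bounded.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:backward} to a compact neighborhood $K_1$ of $K$. Shrink $r_0$ so that $B(x,r_0)\times\{y\}\subset K_1$ whenever $(x,y)\in K$. Choose $r_1\le r$ so that the vertical segments of radius $r_1$ centered in the resulting set $K'$ lie in a compact subset of $\orb$. Below, all implied constants depend only on $K$.

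Let $\{x\}\times J\subset K$. For $\ell\ge1$, let $E_\ell$ be the set of elements of word length $\ell$ that occur in an expanding sequence at some point of $J$. We claim that
\begin{equation}\label{eq:sum}
\sum_{g\in E_\ell}g'(x)=O(1).
\end{equation}
By (iii), $g'(x)=O(|gB(x,r_0)|)$, so it suffices to bound the number of arcs $gB(x,r_0)$, for $g\in E_\ell$, that contain a given point $z$. Fix an expanding sequence $(h_m)$ at $z$. If $z\in gB(x,r_0)$, then (ii), applied with $g^{-1}z$ in place of $x$, gives $m$ with $|h_mg|\le C$. In particular $|h_m|$ is within $C$ of $\ell$. A uniform quasigeodesic ray from $1$ has boundedly many such terms, so there are boundedly many such $g$. This proves \eqref{eq:sum}.

Each $y\in J$ has an expanding sequence containing some $g_y\in E_\ell$. Put $J_y=g_y^{-1}B(g_yy,r_1)$, an arc of length at most $\lambda^{-\ell}$. By (i) and \eqref{eq:increments}, the oscillation of $u(x,\cdot)$ on $J_y$ is $O(g_y'(x))$. Choose finitely many $J_y$ that cover $J$ with multiplicity at most two. For a fixed $g$, at most $1/r_1$ of them have $g_y=g$, since their $g$-images have length $2r_1$. By \eqref{eq:sum}, the sum of the oscillations over this cover is $O(1)$.

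Given a finite partition of $J$, take $\ell$ so large that each arc of the cover meets at most two of its intervals. The sum of the absolute increments of $u(x,\cdot)$ over the partition is then $O(1)$.
\end{proof}

\subsection{Monotonicity}
Here is where the $3$-dimensional flow enters.

\begin{proposition}\label{prop:monotone}
In each domain, $u$ is either constant on every vertical segment or strictly monotone on every vertical segment.
\end{proposition}

\begin{proof}
Say that $u$ \emph{rises} on a vertical segment if $u(x,y_1)<u(x,y_2)$ for some $y_1<y_2$ in the segment, and define \emph{falls} similarly. If $u$ rises on $\{x\}\times J$, then by continuity it rises on every vertical crossing of a thin rectangle $I\times J$. By Lemma~\ref{lem:cross} and \eqref{eq:increments}, it then rises on every vertical segment of the domain. The same holds for falling. So it is enough to rule out that $u$ both rises and falls on every vertical segment of some domain.

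Suppose that it does. Let $K=\{x\}\times J$ be a compact segment in this domain, and take $K'$ from Lemma~\ref{lem:backward}, intersected with the domain. Choose $r_1\le r$ so that the closed vertical segments of radius $r_1$ centered in $K'$ lie in a compact subset of $\orb$. On these segments, the largest rise and the largest fall of $u$ are positive and depend continuously on the center. So they are bounded below. The total variation is bounded above by Lemma~\ref{lem:BV}.

Let $V^+-V^-$ be the Jordan decomposition of the derivative of $u(x,\cdot)$ on $J$, and let $V=V^++V^-$. For $y$ interior to $J$ and an expanding sequence $(g_n)$ at $y$, the arcs $J_n=g_n^{-1}B(g_ny,r_1)$ shrink to $y$. By \eqref{eq:increments} and the bounds just obtained, there is $\delta>0$ such that
\[
V^-(J_n)\ge\delta\,V(J_n)>0\qquad\text{for all large $n$.}
\]
But $V^+$ is nonzero and singular with respect to $V^-$. By the differentiation theorem for measures on the line, which holds for uncentered intervals, $V^-(J_n)/V(J_n)\to0$ for $V^+$-almost every $y$. This is a contradiction.
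\end{proof}

\begin{proof}[Proof of the first statement of Theorem~\ref{th:rigidity}]
Suppose first that $u$ is constant on all vertical segments of $\orb$. We show that it does not depend on $y$ at all. Take $(x,y_1),(x,y_2)\in\orb$ and an expanding sequence $(g_n)$ at $x$. By Lemma~\ref{lem:backward}(i) with the coordinates exchanged, we may pass to a subsequence so that $g_n(x,y_i)\to(b,a_i)\in\orb$. Since $g_n^{-1}\to\pi x$, the convergence property on $\partial G$ gives $\pi a_1=\pi a_2$. So for large $n$,
\[
u(g_nx,g_ny_1)=u(g_nx,a_1)=u(g_nx,a_2)=u(g_nx,g_ny_2),
\]
and $u(x,y_1)=u(x,y_2)$ by \eqref{eq:increments}.

Thus $u$ is a continuous function of $x\in S^1$. Integrating \eqref{eq:u} shows that $\log\gamma'$ has oscillation at most $2\sup|u|$, for every $\gamma\in G$. Since $\gamma'$ has mean $1$, all derivatives are uniformly bounded. This contradicts expansion.

By Proposition~\ref{prop:monotone}, $u$ is therefore strictly monotone on some vertical segment. As $u$ depends on $y$ only through $\pi y$, the map $\pi$ is injective on an arc. By minimality it is locally injective, so distinct points of a fiber are uniformly separated. The set of points of $\partial G$ whose fiber has the maximal cardinality is then closed and invariant, so it is all of $\partial G$. It follows that the fibers vary continuously and that $\pi$ is a finite covering. Hence $\partial G$ is a circle. By the convergence group theorem \cite{Tuk88,Gab92,CJ94}, the action of $G$ on $\partial G$ is conjugate to that of a cocompact Fuchsian group.
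\end{proof}

\section{Examples below $C^2$}\label{sec:examples}

By Proposition~\ref{prop:smooth}, the second statement of Theorem~\ref{th:rigidity} will follow from a Cannon--Thurston map for which $\partial G$ is not a circle and $Q$ is close to $1$.

Take two closed oriented hyperbolic surfaces, each with an oriented simple closed geodesic of the same length, and glue them along these geodesics. Let $G$ be the fundamental group of the resulting complex and $Z$ its universal cover. Then $Z$ is a $\mathrm{CAT}(-1)$ space made of hyperbolic planes. The lifts of the geodesic, which we call \emph{lines}, each lie in exactly two planes. The planes and lines are the vertices and edges of the Bass--Serre tree. The boundary $\partial G$ properly contains a circle, so it is not one.

\begin{lemma}
The group $G$ acts minimally on a circle with a Cannon--Thurston map.
\end{lemma}

\begin{proof}
For a line $e$, let $p_e$ be its forward endpoint. These points are distinct and dense in the boundary circle of each plane. Given a finite subtree $T$, take the disjoint union of the oriented circles $\partial P$ over the planes $P\in T$. For each edge $e$ of $T$, cut the two adjacent circles at $p_e$, and join the strand arriving in each to the strand leaving in the other. Since $T$ is a tree, the result is a single circle $\Sigma_T$, with a natural continuous map $\pi_T\colon\Sigma_T\to\partial Z$.

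For $T\subset T'$, collapsing the added branches gives a monotone map $\Sigma_{T'}\to\Sigma_T$. The inverse limit $\Sigma$ is a circle, and $G$ acts on it preserving orientation.

Fix a base point $o\in Z$. The part of $Z$ beyond an edge $e$, as seen from $o$, is convex and is bounded by $e$. So its boundary has visual diameter $O(e^{-d(o,e)})$. Only finitely many lines meet any ball. Hence the maps $\pi_T$, pulled back to $\Sigma$, converge uniformly to a continuous equivariant map $\Sigma\to\partial Z$. This map is onto, and $G$ is torsion-free, so the action on $\Sigma$ is faithful.

Each oriented edge $e$ of the tree determines a closed arc $I_e\subset\Sigma$, made of the points on the side to which it points. The complement of $I_e$ lies in $I_{\bar e}$, where $\bar e$ is the reversed edge. Every open arc $U$ contains some $I_e$. Choose two translates of $\bar e$ whose arcs are disjoint. Any $z\in\Sigma$ misses one of these arcs, and so lies in a translate of $I_e$. Thus every orbit meets $U$.
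\end{proof}

\begin{proof}[Proof of the second statement of Theorem~\ref{th:rigidity}]
Let $w$ be the least distance between distinct lines. By the collar lemma, $w\to\infty$ as the length of the glued geodesic tends to $0$. Choose $o$ on no line. A geodesic from $o$ crosses lines transversely, and is determined by its initial direction and a choice among three half-planes at each crossing. In length $R$ it makes at most $1+R/w$ crossings. So the ball of radius $R$ about $o$ has area at most $3^{1+R/w}\cdot2\pi\cosh R$, and
\[
Q\le1+\frac{\log3}{w}.
\]
For $w$ large, $1/Q>\alpha$. Proposition~\ref{prop:smooth} then gives a locally discrete, expanding action of class $C^{1+\alpha}$. It is not a Fuchsian lift. Indeed, the elements of such a lift that act trivially on $\partial\HH^2$ form a finite group, so $\partial G$ would be a circle.
\end{proof}

\end{document}
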